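\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}
\def\F{{\mathbb F}_2}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\LL{{\cal L}}
\def\GL{{\rm GL}}
\def\St{{\rm St}}
\def\E{{\rm E}}
\def\proof{\noindent{\bf Proof.} }
\def\qed{\hfill$\square$\bigskip}

\begin{document}
\title{{\sc Finitely presented groups isomorphic to all their non--trivial normal subgroups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finitely presented group, neither simple nor cyclic, which is isomorphic to each of its non--trivial normal subgroups. Every finitely generated group with solvable word problem embeds in such a group.
\end{abstract}

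\section{Introduction}

Say that a group has {\em Hall's property} if it is isomorphic to each of its non--trivial normal subgroups. Simple groups, the infinite cyclic group and free groups of infinite rank have this property, and P.~Hall asked whether there are any others. Obraztsov \cite{O} found others by means of graded diagrams. G\"obel, Paras and Shelah \cite{GPS} then used homogeneous universal structures to obtain examples whose non--trivial normal subgroups form one descending chain.

Finiteness conditions make the property much harder to arrange, since every normal subgroup must inherit them. Lennox, Smith and Wiegold \cite{LSW1} proved that a finitely generated infinite group with Hall's property is cyclic if it has a proper subgroup of finite index. They conjectured the following (see \cite{LSW2}):
\begin{quote}
A finitely generated infinite group with Hall's property is simple or cyclic.
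\end{quote}
We show that this fails even for finitely presented groups. To our knowledge no finitely presented answer to Hall's question was known. We also determine which finitely generated groups embed in examples of our kind.

\begin{quote}
{\bf Main Theorem.} There is a finitely presented group $G$ with a strictly descending series
$$G=G_0\supset G_1\supset G_2\supset\cdots,\qquad \bigcap_k G_k=1,$$
such that the $G_k$ are exactly the non--trivial normal subgroups of $G$, and each is isomorphic to $G$. A finitely generated group embeds in some such $G$ if and only if it has solvable word problem.
\end{quote}

The construction is explicit. In Sections 2 and 3 we build a finitely presented ring $R$, without identity, which is isomorphic to all its non--zero ideals. In Sections 4 and 5 we show that $G=\GL_{10}(R)$ is finitely presented and that its normal subgroups correspond to the ideals of $R$.

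Several ideas are adapted from earlier work. Section 2 uses the infinite sum rings of Wagoner \cite{W} and an algebra version of the twisted Brin--Thompson groups of Belk and Zaremsky \cite{BZ}. The graded algebra of Section 3 deforms a Toeplitz algebra of a right--angled Artin monoid \cite{CL}, and its degree zero part is finitely presented for a reason modelled on Bestvina and Brady \cite{BB}. Frame complexes were used by Khanh \cite{K} to identify the Steinberg and general linear groups of the Leavitt algebra, and a corner argument killing a Steinberg kernel appears in \cite{OA}. The elimination of roots in Lemma \ref{semi} follows Voronetsky \cite{V}. The embedding statement in the Main Theorem uses a theorem from the recent solution of the Boone--Higman conjecture \cite{OA}; the existence of $G$ does not depend on it.

\section{Two finitely presented algebras}

All algebras are associative and over $\F$. They have an identity unless we say otherwise. An element is {\em regular} if it is neither a left nor a right zero divisor. The Leavitt algebra
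$$L=\langle s_0,s_1,t_0,t_1\mid t_is_j=\delta_{ij},\ s_0t_0+s_1t_1=1\rangle$$
is central simple and is graded by $\deg s_i=1=-\deg t_i$. The elements $s_0,s_1$ generate a free algebra, and $L^j\cong L$ as modules for $j\geq1$ (see \cite{AAS}). Since $L$ is spanned by products of a word in the $s_i$ and a word in the $t_i$, each $y\in L$ satisfies
\begin{equation}\label{far}
t_0^k\,y\,s_1^k=t_1^k\,y\,s_0^k=0\qquad\mbox{for all large }k.
\end{equation}

Call an action of a group $\Gamma$ on a set $\Xi$ {\em admissible} if it is faithful and $2$--transitive, $\Gamma$ is finitely presented, and the point stabilizers are finitely generated. For an algebra $C$ put $C\wr\Gamma=C^{\otimes\Xi}\rtimes\Gamma$, and write $y_\xi$ for the copy of $y\in C$ at the place $\xi$. If $C$ is finitely presented and the action is admissible, then $C\wr\Gamma$ is finitely presented. Indeed, as for groups \cite{C}, it suffices to require that one copy $C_\xi$ commute with the stabilizer of $\xi$ and with one other copy.

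Let $\N=\{0,1,\dots\}$, $\Omega=\{1,2,3\}\times\N$ and $o=(1,0)$. Let $H$ be Houghton's group of those permutations of $\Omega$ which are eventually translations on each of the three rays. It contains all finitary permutations and is finitely presented \cite{Br}. Let $\sigma:\Omega\to\Omega\setminus\{o\}$ shift the first ray by one step and fix the others. Transport by $\sigma$ gives an isomorphism $h\mapsto h^\sigma$ of $H$ onto the stabilizer of $o$. Hence the action of $H$ is admissible.

\begin{proposition}\label{U}
There is a finitely presented algebra $U$, with an endomorphism $\tau$ and elements $u,u^*,w,w^*$, such that:
\begin{enumerate}
\item $u^*u=w^*w=1$, $u^*w=w^*u=0$, and $\tau(y)=uyu^*+w\tau(y)w^*$ for all $y\in U$;
\item for any algebra $D$, every ideal of $U\otimes D$ is $U\otimes I$ for an ideal $I$ of $D$.
\end{enumerate}
\end{proposition}

\proof Let $X$ be the set of finitely supported functions $\Omega\to\N$, with the topology of pointwise convergence. A partial injection of $X$ acts on the vector space with basis $X$, as zero where it is undefined; a star denotes the inverse partial map. The group $H$ permutes the coordinates. Let $w_\omega$ add $1$ to the coordinate $\omega$, and put $w=w_o$ and $e_\omega=1-w_\omega w_\omega^*$. Let $u$ move each coordinate $\omega$ to $\sigma\omega$ and put $0$ at $o$, so that $uu^*=e_o$. Let $U$ be generated by $H,u,u^*,w,w^*$.

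Let $\tau(y)$ leave the coordinate $o$ alone and act as $y$ on the other coordinates, identified with $\Omega$ by $\sigma$. Then $\tau(h)=h^\sigma$, $\tau(w_\omega)=w_{\sigma\omega}$ and $\tau(u)=\rho u$, where $\rho\in H$ transposes $o$ and $\sigma o$. The starred generators behave likewise, so $\tau(U)\subseteq U$. Now (i) follows from $\tau(y)u=uy$, $\tau(y)w=w\tau(y)$ and $uu^*+ww^*=1$.

A {\em monomial} is given by finite sets $E,E'\subset\Omega$, a bijection $f:\Omega\setminus E\to\Omega\setminus E'$, functions $\alpha:E\to\N$ and $\beta:E'\to\N$, and a finitely supported $\gamma:\Omega\setminus E\to\Z$. It is the partial map defined at $x$ when $x|_E=\alpha$ and $x+\gamma\geq0$ off $E$. It sends $x$ to the function which is $\beta$ on $E'$ and $x(\omega)+\gamma(\omega)$ at $f\omega$. It is continuous and has clopen domain.

Let $m_1,\dots,m_k$ be monomials with distinct data, numbered so that $|E_1|$ is least. We claim that some $x$ in the domain of $m_1$ has $m_ix\neq m_1x$ for all $i>1$. Take a finite set $W$ containing the $E_i$, the supports of the $\gamma_i$, and a point of disagreement for any two distinct $f_i$ with the same domain. Let $x$ be $\alpha_1$ on $E_1$, take distinct positive multiples of a very large number on $W\setminus E_1$, and vanish elsewhere. If $m_ix$ is defined, then $E_i\subseteq E_1$, so $E_i=E_1$ and $\alpha_i=\alpha_1$. If also $m_ix=m_1x$, the large values show that $f_i=f_1$ and $\gamma_i=\gamma_1$. Then $\beta_i=\beta_1$ and $i=1$. This proves the claim. In particular, monomials are linearly independent.

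Let ${\cal T}=\langle w,w^*\mid w^*w=1\rangle$ and $e=1-ww^*$. Let $\tilde U$ be obtained from ${\cal T}\wr H$ by adjoining $u,u^*$ with the relations
$$u^*u=1,\quad uu^*=e_o,\quad \rho e_oe_{\sigma o}=e_oe_{\sigma o},\quad uy=\tau(y)u,\quad yu^*=u^*\tau(y).$$
Here $y$ runs through a finite generating set of ${\cal T}\wr H$, on which $\tau$ is defined by the formulas above. Thus $\tilde U$ is finitely presented and maps onto $U$.

The algebra ${\cal T}$ is spanned by the elements $w^k$, $w^{*k}$ and $w^iew^{*j}$. So ${\cal T}\wr H$ is spanned by products $y$ of an element of $H$ and a tensor of such elements. Each such $y$ acts as a monomial, where $E$ is the set of places with a factor $w^iew^{*j}$. By the third relation, $\prod_{\omega\in E}e_\omega$ absorbs every permutation of $E$. Hence the image of $y$ in $\tilde U$ depends only on this monomial.

Grade $\tilde U$ by $\deg u=1=-\deg u^*$. Since $y=u^*\tau(y)u$, an element of degree $d$ is a sum of terms $u^{*i}yu^j$ with $y$ as above and with $i,j$ fixed, $j-i=d$. Since $u^ju^{*j}=e_oe_{\sigma o}\cdots e_{\sigma^{j-1}o}$, we may assume that each $y$ prescribes input $0$ at the first $j$ places of the first ray and output $0$ at the first $i$ places. Distinct such $y$ give distinct monomials $u^{*i}yu^j$, with $|E'|-|E|=d$. By linear independence $\tilde U\cong U$. We also see that $U$ is spanned by monomials.

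For (ii), let $\sum m_i\otimes d_i$ lie in an ideal, with $m_1$ and $x$ as in the claim. Choose basic open sets $Z\ni x$ and $Z'\ni m_1x$ such that $m_1$ maps all of $Z$ into $Z'$ and no other $m_i$ maps a point of $Z$ into $Z'$. The indicator $1_Z$ has the form $y(\prod_{\omega\in E}e_\omega)y^*$, with $y$ a product of elements $w_\omega$, and the middle factor is conjugate to some $u^ju^{*j}$. So $1_Z,1_{Z'}\in U$, and $b1_Za=1$ for some $a,b\in U$. Also $m_1^*\in U$, and $m_1^*1_{Z'}m_i1_Z=\delta_{1i}1_Z$. Hence the ideal contains $1\otimes d_1$, and by induction every $1\otimes d_i$. \qed

\begin{proposition}\label{A}
Let $\Gamma$ have an admissible action (for instance $\Gamma=H$). There is a finitely presented simple algebra $A$ with $\Gamma\leq A^\times$, an endomorphism $\theta$ of $A$, and elements $c,r,\lambda,\mu\in A$, such that:
\begin{enumerate}
\item $c$ commutes with $\theta(A)$, $r=c\,\theta(r)$, and $\lambda r\mu=1$;
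\item $r$ and all $\theta^k(c)$, $k\geq0$, are regular, and no $\theta^k(c)$ has a left inverse.
\end{enumerate}
\end{proposition}

\proof Put $\bar c=1+s_0\in L$. Looking at lowest homogeneous components shows that $\bar c$ is regular. It has no left inverse, since one would have the components $s_0^j$ for all $j\geq0$.

Let ${\cal M}$ be the submonoid of $L$ generated by $\bar c,s_1,t_1$. Since
\begin{equation}\label{mon}
t_1\bar c=t_1,\qquad t_1s_1=1,
\end{equation}
each element is $vt_1^k$ with $v$ a word in $\bar c,s_1$. These expressions are distinct. Indeed $\bar c,s_1$ generate a free algebra, and if $vt_1^k=v't_1^{k'}$ with $k<k'$, then right multiplication by $s_1^ks_0$ gives $vs_0=0$. So (\ref{mon}) presents ${\cal M}$. For each $m\in{\cal M}$ there are $m',m''\in{\cal M}$ with $m'mm''=1$, because a high power of $t_1$ times $m$ is a power of $t_1$.

For $m\in{\cal M}$ let $\LL_m$ be spanned by the tensors $\bigotimes_{\omega\in\Omega}y_\omega$ with $y_\omega=m$ for almost all $\omega$. Formally, it is the direct limit of the spaces $L^{\otimes E}$, $E\subset\Omega$ finite, under tensoring with copies of $m$. Let $\hat m\in\LL_m$ be the constant tensor. With placewise multiplication, $\LL=\bigoplus_m\LL_m$ is an algebra. Put
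$$A=(\LL\rtimes H)\otimes(L\wr\Gamma),\qquad c=\bar c_o,\qquad r=\hat{\bar c}.$$
Let $\theta$ move tensor factors by $\sigma$ and put $1$ at $o$, send $h$ to $h^\sigma$, and fix $L\wr\Gamma$. Then (i) is clear.

The algebra $A$ is the direct sum of the spaces $(\LL_m\otimes L^{\otimes\Xi})g$, $g\in H\times\Gamma$. Multiplication on either side by $r$, or by $\theta^k(c)=\bar c_{\sigma^ko}$, is injective on each of them and sends distinct ones into distinct ones. So these elements are regular. A left inverse of $\bar c_\omega$ would give one in some $L^{\otimes E}$. Applying a linear functional with $1\mapsto1$ at the other places would give one in $L$. This proves (ii).

{\em Simplicity.} We first show that $\LL'=\LL\otimes L^{\otimes\Xi}$ is simple. In a non--zero ideal choose $y\neq0$ with as few non--zero components $y_m$ as possible. Choose a place $\omega\in\Omega$ at which each $y_m$ has the factor $m$. If $m\neq m'$, they are linearly independent, and as $L$ is central simple, some operator $z\mapsto\sum b_iza_i$ on $L$ sends $m$ to $1$ and $m'$ to $0$. Applying it at $\omega$ shows that $y$ has only one component $y_m$. Finite tensor powers of $L$ are simple, so the ideal contains $\hat m$, and hence $1$.

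It follows that a non--zero ideal of $A=\LL'\rtimes(H\times\Gamma)$ contains an element $y=1+\sum_{g\neq1}y_gg$. Given $g\neq1$, choose a place $\omega\in\Omega\sqcup\Xi$ with $\omega'=g\omega\neq\omega$, and replace $y$ by
$$(t_0^k)_\omega(t_1^k)_{\omega'}\;y\;(s_0^k)_\omega(s_1^k)_{\omega'}.$$
This keeps the term $1$ and creates no new terms. For large $k$ it kills the $g$--term, by (\ref{far}) at the place $\omega'$. Repeating this, we reach $1$.

{\em Finite presentation.} It suffices to treat $\LL\rtimes H$. Adjoin to $L\wr H$ elements $\tilde m,z_m$ for $m\in\{\bar c,s_1,t_1\}$. Require that the $\tilde m$ commute with $H$ and satisfy (\ref{mon}), that $z_m$ commute with $L_o$, and that $\tilde m=m_oz_m$. Call the resulting finitely presented algebra $\tilde A$. It maps onto $\LL\rtimes H$ with $\tilde m\mapsto\hat m$, and $\tilde m$ is defined multiplicatively for all $m\in{\cal M}$.

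Let $Z_E$ be the centralizer of $L^{\otimes E}$ in $\tilde A$, and put $m_E=\prod_{\omega\in E}m_\omega$. We claim that $\tilde m=m_Ez_{m,E}$ for some $z_{m,E}\in Z_E$. Such an element is unique, being equal to $m'_E\tilde mm''_E$. For $|E|=1$ the claim follows by conjugation and multiplication. If $\tilde m=m_Ez=m_\omega z'$ with $\omega\notin E$, $z\in Z_E$ and $z'\in Z_{\{\omega\}}$, then $z=m_\omega z''$, where $z''=m'_Ez'm''_E\in Z_{\{\omega\}}$. Also $z''=m'_\omega zm''_\omega\in Z_E$. The claim follows by induction.

By uniqueness, $y\otimes m^{\otimes(\Omega\setminus E)}\mapsto yz_{m,E}$ is a well--defined, multiplicative and $H$--equivariant map $\LL\to\tilde A$. It extends to a surjective homomorphism $\LL\rtimes H\to\tilde A$ which is a section of the natural map. Hence $\tilde A\cong\LL\rtimes H$. \qed

\section{A ring isomorphic to all its non--zero ideals}

Take twelve {\em letters} $p_i,q_i$, with {\em index} $i\in\{1,\dots,6\}$. Two letters are {\em independent} if their indices differ and at least one of them is a $q$. Let $M$ be the monoid generated by the letters, subject to the commutation of independent letters. It is cancellative. For distinct letters $\ell,m$ and $\alpha\in M$, we have $m\alpha\in\ell M$ if and only if $\ell,m$ are independent and $\alpha\in\ell M$. Write $|\alpha|$ for the length of $\alpha$ and $d(\alpha)$ for the number of $p$'s in it.

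Put $(\theta_\ell,c_\ell)=(\theta,c)$ if $\ell$ is a $p$, and $(\theta_\ell,c_\ell)=({\rm id},1)$ if $\ell$ is a $q$. Let $T$ be generated by $A$ and symbols $\ell,\ell^*$, for all letters $\ell$, subject to
\begin{equation}\label{T}
\begin{array}{ll}
a\ell=\ell\theta_\ell(a),\quad \ell^*a=\theta_\ell(a)\ell^*,\quad \ell^*\ell=c_\ell&(a\in A),\\[2pt]
\ell m=m\ell,\quad m^*\ell^*=\ell^*m^*,\quad \ell^*m=m\ell^*&(\ell,m\mbox{ independent}),\\[2pt]
\ell^*m=0&(\ell\neq m\mbox{ not independent}).
\end{array}
\end{equation}
For $\beta=\ell_1\cdots\ell_k$ put $\beta^*=\ell_k^*\cdots\ell_1^*$. Grade $T=\bigoplus T_k$ by $\deg\ell=1=-\deg\ell^*$ and $\deg A=0$. Let $B=T_0$, and $J_k=T_kT_{-k}$ for $k\geq0$.

The $J_k$ will be the non--zero ideals of $B$. The $q$'s serve to make $B$ finitely presented, while the lack of a left inverse for $c$ prevents further ideals from splitting off.

\begin{lemma}\label{nf}
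Each element of $T$ is uniquely a finite sum $\sum\alpha a_{\alpha\beta}\beta^*$ with $\alpha,\beta\in M$ and $a_{\alpha\beta}\in A$.
\end{lemma}

\proof For existence, use (\ref{T}) to move starred letters to the right and coefficients to the middle. For uniqueness, let ${\cal F}$ be the free right $A$--module with basis $[\alpha]$, $\alpha\in M$. Define right $A$--linear operators by
$$a[\alpha]=[\alpha]\theta^{d(\alpha)}(a),\qquad \ell[\alpha]=[\ell\alpha],\qquad \ell^*[\ell\alpha]=[\alpha]\theta^{d(\alpha)}(c_\ell),$$
with $\ell^*[\alpha]=0$ for $\alpha\notin\ell M$. These satisfy (\ref{T}), because $c$ commutes with $\theta(A)$. We have $\beta^*[\beta]=[1]c_\beta$, where $c_\beta=\prod_{i<d(\beta)}\theta^i(c)$ is regular. Given a sum with some non--zero coefficient, choose a shortest $\beta$ that occurs in it. The sum sends $[\beta]$ to $\sum_\alpha[\alpha]a_{\alpha\beta}c_\beta\neq0$. \qed

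Thus $T_k=\sum_{|\alpha|=k}\alpha B$ and $T_{-k}=\sum_{|\beta|=k}B\beta^*$ for $k\geq0$. The ideal $J_k$ of $B$ is spanned by the $\alpha a\beta^*$ with $|\alpha|=|\beta|\geq k$. In particular $B=A\oplus J_1$ and $\bigcap J_k=0$.

\begin{proposition}\label{Bfp}
The algebra $B$ is finitely presented.
\end{proposition}

\proof Put $q=q_1$. We define an algebra $\tilde B$ generated by $A$ and symbols $[\ell m^*]$, which are to map to the elements $\ell m^*\in B$. Let $S$ consist of these symbols and a finite generating set of $A$ containing $1$. The {\em support} of $[\ell m^*]$ is the set of indices of $\ell$ and $m$; elements of $A$ have empty support. Put
$$y_k=[qq_k^*],\qquad y_k'=[q_kq^*],\qquad g^{(k)}=y_kgy_k'.$$
If $k$ is outside the support of $g$, then $q_k$ and $q_k^*$ commute with $g$ in $T$, so $g^{(k)}$ maps to $qgq^*$.

The relations of $\tilde B$ are those of $A$ together with two finite families, both of which hold in $B$. The first family is
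\begin{equation}\label{fam1}
y_ky_k'y_k=y_k,\quad y_k'y_ky_k'=y_k',\quad y_k'y_kg=gy_k'y_k,\quad g^{(k)}=g^{(l)},
\end{equation}
for $g\in S$ and $k,l$ outside the support of $g$. For the second, put $\ell_0=[\ell q^*]$, $\ell_0^*=[q\ell^*]$ and $a_0=a$. In each relation let $g_1$ stand for $(g_0)^{(k)}$, where $k$ is different from $1$ and from the indices of the letters in that relation. We impose $[\ell m^*]=\ell_0m_0^*$ for all letters and, for $a\in S\cap A$ and under the same conditions as in (\ref{T}),
\begin{equation}\label{fam2}
\begin{array}{c}
a_0\ell_0=\ell_0\theta_\ell(a)_1,\quad \ell_0^*a_0=\theta_\ell(a)_1\ell_0^*,\quad \ell_0^*\ell_0=(c_\ell)_1,\\[2pt]
\ell_0m_1=m_0\ell_1,\quad m_1^*\ell_0^*=\ell_1^*m_0^*,\quad \ell_0^*m_0=m_1\ell_1^*,\\[2pt]
\ell_0^*m_0=0.
\end{array}
\end{equation}

For $g\in S$ define $\psi(g)=g^{(k)}$, with any $k$ outside the support of $g$. At most five indices occur in any one defining relation $f=0$, so there is an index $j$ which does not occur in it. By (\ref{fam1}), substituting $\psi(g)$ for each $g$ turns $f$ into $y_jfy_j'=0$. So $\psi$ extends to a non--unital endomorphism of $\tilde B$, which lifts $b\mapsto qbq^*$. For $h\geq0$ put $g_h=\psi^h(g_0)$, where $g$ is a letter, a starred letter or an element of $A$. Then (\ref{fam2}) holds for all $a\in A$, and with all subscripts raised by any $h\geq0$.

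Consider words in letters, starred letters and elements of $A$ which have degree $0$ and whose initial segments all have degree $\geq0$. Lift such a word to $\tilde B$ by giving each factor a subscript, namely the smaller of the degrees of the initial segments ending just before and just after it. Since $q^*q=1$, the lift maps to the value of the word in $B$.

Each step in the reduction of such a word to normal form $\alpha a\beta^*$ keeps all initial segments of degree $\geq0$. It can be carried out on the lifts by a raised relation (\ref{fam2}). These relations also show that the lift of $\alpha a\beta^*$ depends only on $\alpha,\beta\in M$ and, linearly, on $a$. The generators of $\tilde B$ are lifts, and products of lifts are lifts. So $\tilde B$ is spanned by lifts of normal forms, and $\tilde B\to B$ is bijective by Lemma \ref{nf}. \qed

\begin{lemma}\label{local}
Every $b\in B\setminus J_1$ generates $B$ as an ideal.
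\end{lemma}

\proof Since $B/J_1=A$ is simple, we may assume that $b\in1+J_1$. Let $I=BbB$ and $\pi=p_1p_2\cdots p_6$. Let $\alpha_k$ be the initial segment of length $k$ of $\pi\pi\pi\cdots$, and put $b_k=\alpha_k^*b\alpha_k\in B$. Then
\begin{equation}\label{contain}
I\supseteq T_k(Bb_kB)T_{-k}.
\end{equation}

We claim that $b_k\notin J_1$. Let $k\geq1$. In ${\cal F}$, the only starred letter which does not kill $[\alpha_k]$ is $p_1^*$, and it produces the right factor $\theta^{k-1}(c)$. So the coefficient $a$ of $[\alpha_k]$ in $b[\alpha_k]$ lies in $1+A\theta^{k-1}(c)$. It is non--zero by Proposition \ref{A}(ii). Therefore $b_k[1]=[1]c_{\alpha_k}a\neq0$, whereas $J_1$ kills $[1]$. This proves the claim. Hence $Bb_kB+J_1=B$, and (\ref{contain}) gives $J_k\subseteq I+J_{k+1}$ for all $k$.

Next, $b_{6N}\in A$ for large $N$. To see this, consider a term $\gamma a\delta^*$ of $b$ with $|\gamma|=|\delta|<N$. Each $q_j^*$ passes the $p_i$ with $i\neq j$ and is killed by $p_j$. So $\delta^*\pi^N=0$ unless $\pi^N=\delta\delta'$, in which case $\delta^*\pi^N\in\delta'A$. The same holds on the other side for $\gamma$. Thus $\pi^{*N}\gamma a\delta^*\pi^N$ is zero unless $\gamma=\delta$ is an initial segment of $\pi^N$, and then it lies in $A\delta'^*a\delta'A\subseteq A$.

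As $b_{6N}$ is a non--zero element of the simple algebra $A$, (\ref{contain}) gives $J_{6N}\subseteq I$. Descending induction yields $B=J_0\subseteq I$. \qed

Put $\Lambda=L\otimes U\otimes B$ and $I_k=L\otimes U\otimes J_k$. Let $R$ be the vector space $\Lambda$ with the new product
$$y\circ y'=y\,r\,y'.$$
This is an algebra without identity, and the $I_k$ are ideals of it with zero intersection.

\begin{theorem}\label{ring}
\begin{enumerate}
\item $R$ is finitely presented, and $\Lambda$ embeds in $R$.
\item There is an injective endomorphism $\varphi$ of $R$ with $\varphi(I_k)=I_{k+1}$ for all $k\geq0$.
\item $R\circ y\circ R=R$ for all $y\in R\setminus I_1$.
\item $R/I_1$ has zero centre.
\end{enumerate}
In particular, the non--zero ideals of $R$ are the $I_k$, and all are isomorphic to $R$.
\end{theorem}

\proof (i) As $\lambda r\mu=1$, the map $\kappa(y)=\mu y\lambda$ is a homomorphism $\Lambda\to R$, with $\lambda\circ\kappa(y)\circ\mu=y$ and $\mu\circ\lambda=\kappa(r)$. In particular $\kappa$ is injective. Let $\tilde R$ be the non--unital algebra generated by a copy $\tilde\kappa(\Lambda)$ of the finitely presented algebra $\Lambda$ and two elements $\tilde\lambda,\tilde\mu$. Impose $\tilde\mu\tilde\lambda=\tilde\kappa(r)$. Also impose $g=\tilde\lambda\tilde\kappa(\bar g)\tilde\mu$ for each of the finitely many generators $g$, where $\bar g\in\Lambda$ is its image in $R$. Then $y\mapsto\tilde\lambda\tilde\kappa(y)\tilde\mu$ is a surjective homomorphism $R\to\tilde R$ and a section of $\tilde R\to R$. So $\tilde R\cong R$.

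(ii) The idempotents $\varepsilon_i=q_iq_i^*$ generate a finite Boolean algebra $K$ which commutes with $A$. For $1\leq i\leq6$ put
$$d_i=\prod_{j<i}(1-\varepsilon_j),\quad z_i=q_id_i,\quad z_i'=d_iq_i^*,$$
$$d_{6+i}=\prod_{j\neq i}(1-\varepsilon_j),\quad z_{6+i}=p_id_{6+i},\quad z_{6+i}'=d_{6+i}p_i^*.$$
In each case the idempotent commutes with the letter and the starred letter beside it. From (\ref{T}), from $q_i^*(1-\varepsilon_i)=(1-\varepsilon_i)q_i=0$, and from $p_i^*rp_i=c\theta(r)=r$, we get
$$z_i'rz_j=\delta_{ij}\,rd_i\qquad(1\leq i,j\leq12).$$
Moreover $q_i=z_i+\sum_{j<i}z_jq_j^*q_i$, and $p_i-z_{6+i}=(1-d_{6+i})p_i\in\sum_jq_jB$. So $T_1=\sum z_iB$, and symmetrically $T_{-1}=\sum Bz_i'$.

Let $d={\rm diag}(d_1,\dots,d_{12})$. Since $d_1=1$, the matrix $d$ has rank at least one on each direct factor $\F$ of $K$. As $L^j\cong L$, there are a column $v$ and a row $v'$ over $L\otimes K$ with $vv'=d$ and $v'v=1$. Their entries commute with $r$. In $T'=L\otimes U\otimes T$ put $z=\sum z_iv_i$ and $z'=\sum v_i'z_i'$. Then
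$$z\Lambda=T'_1,\qquad \Lambda z'=T'_{-1},\qquad z'rz=r.$$
Hence $\varphi(y)=zyz'$ is an endomorphism of $R$, and $\varphi(I_k)=I_{k+1}$. Any $y\neq0$ equals $\varphi^k(y_0)$ for some $k$ and some $y_0\notin I_1$. Then
$$z'^{\,k+1}\,r\,\varphi(y)\,r\,z^{k+1}=ry_0r,$$
which is non--zero because $r$ is regular in $\Lambda/I_1=L\otimes U\otimes A$. So $\varphi$ is injective.

(iii) We have $R\circ y\circ R=\Lambda ryr\Lambda$, and $ryr\notin I_1$. By Proposition \ref{U}(ii) and the central simplicity of $L$, this ideal of $\Lambda$ is $L\otimes U\otimes I$ for an ideal $I\not\subseteq J_1$ of $B$. Lemma \ref{local} gives $I=B$.

(iv) The algebra $\bar\Lambda=L\otimes U\otimes A$ is simple. Suppose that $0\neq y\in\bar\Lambda$ and $yrx=xry$ for all $x\in\bar\Lambda$. Then $\bar\Lambda ry=yr\bar\Lambda$ is a non--zero ideal, so $1=xry=xyr$ for some $x$. Since $r=\theta(r)c$, the element $c$ has a left inverse in $\bar\Lambda$, and hence in $A$. This is a contradiction.

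The last assertion follows from (ii) and (iii). \qed

\section{General linear and Steinberg groups}

From now on the product of $R$ is written as juxtaposition. For an algebra $Q$, with or without identity, $\St_n(Q)$ is the group with generators $x_{ij}(y)$, where $1\leq i\neq j\leq n$ and $y\in Q$, and relations
$$x_{ij}(y)x_{ij}(y')=x_{ij}(y+y'),\qquad [x_{ij}(y),x_{jk}(y')]=x_{ik}(yy')\quad(i\neq k),$$
$$[x_{ij}(y),x_{kl}(y')]=1\quad(j\neq k,\ i\neq l).$$
Here $[g,h]=ghg^{-1}h^{-1}$. The group $\GL_n(Q)$ consists of the invertible matrices in $1+M_n(Q)$. Its subgroup $\E_n(Q)$ is generated by the elementary matrices $e_{ij}(y)$, which are the images of the $x_{ij}(y)$. The standard columns and rows are $e_i$ and $e_i^t$.

We use the following immediate consequence of the relations.
\begin{quote}
$(\dagger)$ A word in generators with indices in a set $J\not\ni k$ normalizes the abelian groups generated by the $x_{ik}(y)$, and by the $x_{ki}(y)$, for $i\in J$. It acts on them as its matrix acts on columns and rows.
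\end{quote}

Let $D$ be any algebra and $\Delta=L\otimes U\otimes D$. Until the end of Theorem \ref{unital}, all groups are taken over $\Delta$.

A {\em pair} $\xi=(\xi^+,\xi^-)$ consists of a column and a row of length $n$ with $\xi^-\xi^+=1$. The group $\GL_n$ acts by $g\xi=(g\xi^+,\xi^-g^{-1})$. The stabilizer of the standard pair $\epsilon_i=(e_i,e_i^t)$ is a copy of $\GL_{n-1}$. Pairs $\xi,\eta$ are {\em orthogonal} if $\xi^-\eta^+=\eta^-\xi^+=0$. A {\em frame} is a finite set of mutually orthogonal pairs, possibly empty, such that some further pair is orthogonal to all of them.

A {\em part} of $\xi$ is a pair $(\xi^+a,b\xi^-)$ with $ba=1$. Whatever is orthogonal to $\xi$ is orthogonal to its parts. Every pair can be {\em split} into two orthogonal parts $(\xi^+s_i,t_i\xi^-)$. Furthermore:
\begin{quote}
$(\ddagger)$ Given pairs $\xi_1,\dots,\xi_m,\eta$, there are parts $\xi_j'$ of the $\xi_j$ and a part $\eta'$ of $\eta$ such that $\eta'$ is orthogonal to every $\xi_j'$.
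\end{quote}
By (\ref{far}), we can take $\xi_j'=(\xi_j^+s_0^k,t_0^k\xi_j^-)$ and $\eta'=(\eta^+s_1^k,t_1^k\eta^-)$ with $k$ large.

\begin{lemma}\label{frames}
\begin{enumerate}
\item $\GL_n=\E_n\GL_{n-1}$ for $n\geq2$.
\item Let $n\geq4$. Homomorphisms from the stabilizers of $\epsilon_1,\epsilon_2,\epsilon_3$ to a group, which agree on the pairwise intersections, extend to $\GL_n$.
\end{enumerate}
\end{lemma}

\proof For a frame $F$ let ${\cal G}(F)$ be the following graph. Its vertices are the $\xi\notin F$ such that $F\cup\{\xi\}$ is a frame, and distinct vertices $\xi,\eta$ are adjacent if $F\cup\{\xi,\eta\}$ is a frame. By splitting, every vertex lies in a triangle. Given vertices $\xi_1,\xi_2$, apply $(\ddagger)$ with $\eta$ orthogonal to $F$, and split $\eta'$. This gives a common neighbour of $\xi_1'$ and $\xi_2'$. Every neighbour of $\xi_j$ is a neighbour of $\xi_j'$. So ${\cal G}(F)$ is connected, and as it contains a triangle, its bipartite double cover is connected too.

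If $\eta$ is orthogonal to $\epsilon_1$, then
$$(1+e_1\eta^-)(1+\eta^+e_1^t)(1+e_1\eta^-)$$
lies in $\E_n$ and sends $\epsilon_1$ to $\eta$. By connectedness, $\E_n$ is transitive on the vertices of ${\cal G}(\emptyset)$ for $n\geq2$. This gives (i). Applying the same fact in the remaining coordinates, we see that for $n\geq4$ the group $\E_n$ is transitive on ordered frames of each size at most $3$.

Let $Y$ be the complex whose vertices are the $(i,\xi)$, with colour $i\in\{1,2,3\}$ and $\{\xi\}$ a frame. Vertices span a simplex if their colours are distinct and their pairs are distinct and form a frame. Then $\GL_n$ acts on $Y$, and the triangle with vertices $(i,\epsilon_i)$ is a strict fundamental domain. By the standard theorem on such actions \cite[II.12.21]{BH}, (ii) follows once $Y$ is connected and simply connected.

The link of $(i,\xi)$ is the bipartite double cover of ${\cal G}(\{\xi\})$, so it is connected. The part of $Y$ with colours $1,2$ is the double cover of ${\cal G}(\emptyset)$, so $Y$ is connected. Since links are connected, any loop is homotopic to an edge loop which avoids colour $3$. Let $\xi_1,\dots,\xi_m$ be its pairs, and apply $(\ddagger)$ with any $\eta$.

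The link of $(i,\xi_j)$ is connected and is contained in the link of $(i,\xi_j')$. So we may replace the $\xi_j$ by the $\xi_j'$, one at a time, without changing the homotopy class. Split $\eta'$, and let $\eta''$ be one of the two parts. The new loop lies in the link of $(3,\eta'')$, so it is contractible. \qed

\begin{theorem}\label{unital}
For $n\geq10$, the map $\St_n(\Delta)\to\GL_n(\Delta)$ is an isomorphism.
\end{theorem}

\proof Extend $\tau$ to $\Delta$ by the identity on $L$ and $D$, and put $\iota_0(y)=uyu^*$ and $\iota_1(y)=wyw^*$. Each of the maps $\iota=\tau,\iota_0,\iota_1$ induces endomorphisms of $\St_m$ and $\GL_m$, by $x_{ij}(y)\mapsto x_{ij}(\iota y)$ and $1+y\mapsto1+\iota y$. In $\GL_m$, and in $\St_m$ for $m\geq3$, we have
\begin{equation}\label{swindle}
\tau(g)=\iota_0(g)\,\iota_1(\tau(g)).
\end{equation}
For $\GL_m$ this is Proposition \ref{U}(i). For $\St_m$ it holds on generators, and the images of $\iota_0$ and $\iota_1$ commute. The only case needing comment is that of opposite roots, where one writes $x_{ji}(\iota_1y)=[x_{jk}(\iota_1y),x_{ki}(\iota_11)]$.

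If $ba=1$, then
$$h=\begin{pmatrix}a&1+ab\\0&b\end{pmatrix}=e_{12}(a)e_{21}(b)e_{12}(a)\begin{pmatrix}0&1\\1&0\end{pmatrix}$$
lies in $\E_2$, and its inverse has first row $(b,0)$. Take $(a,b)=(u,u^*)$ or $(w,w^*)$. Conjugation by $h$ shows that $\iota_j(g)$ is conjugate to $g$ in $\GL_2$ for $g\in\GL_1$. By (\ref{swindle}) and the Whitehead lemma \cite[\S3]{M}, $\GL_1\subseteq[\GL_2,\GL_2]\subseteq\E_4$. With Lemma \ref{frames}(i), this gives $\GL_n=\E_n$ for $n\geq4$.

Let $K_n$ be the kernel of $\St_n\to\GL_n$. By $(\dagger)$, for $m<n$ the image of $K_m$ under any coordinate embedding is central in $\St_n$. Let $n\geq6$, and let $Z$ be generated by the images of $K_{n-1}$. The stabilizers of $\epsilon_1,\epsilon_2,\epsilon_3$ are copies of $\St_{n-1}/K_{n-1}$, so they map to $\St_n/Z$. These maps agree on the pairwise intersections, which are copies of $\GL_{n-2}=\E_{n-2}$. By Lemma \ref{frames}(ii), they extend to an inverse of $\St_n/Z\to\GL_n$. So $K_n=Z$. By induction, $K_n$ is generated by images of $K_5$.

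It remains to show that $K_5$ dies in $\St_{10}$. For $i\leq5$ lift $h$ to a word $h_i$ with indices $i,i+5$. By $(\dagger)$, for $k\leq5$, conjugation by $h_i$ sends $x_{ik}(y)$ to $x_{ik}(ay)$ and $x_{ki}(y)$ to $x_{ki}(yb)$. It fixes the other generators of $\St_5$. So $h_1\cdots h_5$ conjugates the image of any $g\in\St_5$ to that of $\iota_j(g)$. If $g\in K_5$, then also $\tau(g)\in K_5$, and both are central in $\St_{10}$. There (\ref{swindle}) reads $\tau(g)=g\,\tau(g)$, so $g=1$. \qed

To pass to $R$, put $y^\flat=y\lambda$, the product being taken in $\Lambda$. Then $y\mapsto y^\flat$ is additive, and in $R$ we have
\begin{equation}\label{flat}
y=y^\flat\mu,\qquad (yy')^\flat=y\,y'^\flat.
\end{equation}

\begin{lemma}\label{semi}
Let $Q=R\oplus Q_0$ be an algebra in which $R$ is an ideal and $Q_0$ is a subalgebra containing $1$. Then $\St_n(Q)=\St_n(R)\rtimes\St_n(Q_0)$ for $n\geq5$.
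\end{lemma}

\proof Let $P$ be the group presented by those generators of $\St_n(R)$ other than $x_{12}(y),x_{21}(y)$, and by those relations which involve only them. We first show that $P\cong\St_n(R)$.

For $k\geq3$ put $c_k(y,y')=[x_{1k}(y),x_{k2}(y')]\in P$. For distinct $k,l\geq3$, conjugate the relation $[x_{lk}(y'),x_{k2}(y'')]=x_{l2}(y'y'')$ by $x_{1l}(y)$. Since $x_{l2}$ commutes with $x_{1k}$ and $x_{k2}$, this gives
$$c_k(yy',y'')=c_l(y,y'y'').$$
By (\ref{flat}), $c_k(y,y')=c_l((yy')^\flat,\mu)$. As there are at least three indices $\geq3$, this element depends only on $yy'$. Call it $x_{12}(yy')$.

If $i\neq2$ and $j\neq1$, choose $k\notin\{1,2,i,j\}$. Then $x_{ij}$ commutes with both entries of $c_k$, and so with $x_{12}$. This covers first the generators of $P$, and then $x_{12}$ itself. It follows that $x_{12}(y)=c_k(y^\flat,\mu)$ is additive in $y$. For $j\geq3$ and $k\neq j$, the two entries of $c_k$ act by their matrices on the column group generated by $x_{1j},x_{2j},x_{kj}$. Hence $[x_{12}(y),x_{2j}(y')]=x_{1j}(yy')$. Rows give $[x_{j1}(y),x_{12}(y')]=x_{j2}(yy')$ in the same way. Define $x_{21}$ symmetrically. All relations of $\St_n(R)$ now hold in $P$, so $P\cong\St_n(R)$.

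For a column $v\in R^2$ write $x_{\bullet k}(v)=x_{1k}(v_1)x_{2k}(v_2)$, and define $x_{k\bullet}(v')$ for rows likewise. The relations of $P$ are equivalent to the Steinberg relations for the indices $\bullet,3,\dots,n$, with matrix products as coefficients. They are therefore invariant under $v\mapsto gv$, $v'\mapsto v'g^{-1}$ for $g\in\GL_2(Q_0)$. So $e_{12}(a)$, and by symmetry each $e_{ij}(a)$ with $a\in Q_0$, induces an automorphism of $\St_n(R)$. On $x_{kl}(y)$ with $(k,l)\neq(j,i)$ it is given by the Steinberg relations.

A Steinberg relation involves at most four indices. For a fifth index $k$, the group $\St_n(R)$ is generated by the $x_{ik}(y)$ and $x_{ki}(y)$, on which our automorphisms act as matrices. Hence they define an action of $\St_n(Q_0)$. By $(\dagger)$, this action is compatible with conjugation in $\St_n(Q)$, so the semidirect product maps to $\St_n(Q)$. The elements $x_{ij}(y)x_{ij}(a)$ of the semidirect product satisfy the Steinberg relations for the coefficients $y+a\in Q$. This gives the inverse map. \qed

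\begin{theorem}\label{fp}
For $n\geq10$, the group $\GL_n(R)$ equals $\E_n(R)$ and is finitely presented.
\end{theorem}

\proof We have $R=L\otimes U\otimes R_0$, where $R_0$ is $B$ with the product $yry'$. Put $Q_0=L\otimes U$ and $Q=L\otimes U\otimes(R_0\oplus\F)=R\oplus Q_0$. Theorem \ref{unital} applies to both $Q$ and $Q_0$. By Lemma \ref{semi},
$$\St_n(R)\cong\ker\big(\GL_n(Q)\to\GL_n(Q_0)\big)=\GL_n(R).$$
Lemma \ref{semi} also gives $\St_n(R\oplus\F)=\St_n(R)\rtimes\St_n(\F)$, and $\St_n(\F)$ is finite \cite[\S9]{M}. Krsti\'c and McCool \cite[Theorem 3]{KM} proved that $\St_n$ of a finitely presented ring with identity is finitely presented for $n\geq4$. By Theorem \ref{ring}(i), this applies to $R\oplus\F$. So the subgroup $\St_n(R)$ of finite index is finitely presented. \qed

\section{Normal subgroups of $\GL_{10}(R)$}

Put $G=\GL_{10}(R)$ and $G_k=\GL_{10}(I_k)$. The $G_k$ form a strictly descending series of normal subgroups with trivial intersection. Applied to entries, $\varphi$ gives an injective endomorphism of $G$ with $\varphi(G_k)=G_{k+1}$.

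\begin{theorem}\label{normal}
If $N$ is a normal subgroup of $G$ which is not contained in $G_1$, then $N=G$.
\end{theorem}

\proof We first find $g\in N$ with an off--diagonal entry outside $I_1$. Take $g\in N\setminus G_1$, and suppose that modulo $I_1$ it is diagonal, with entries $1+y_i$. If it commuted with every $e_{ij}(x)$ modulo $I_1$, then $y_ix=xy_j$ in $R/I_1$ for all $x$ and all $i\neq j$. Using three indices, each $y_i$ would be central, and hence zero by Theorem \ref{ring}(iv). So some $[g,e_{ij}(x)]$ has its $(i,j)$ entry outside $I_1$. After renumbering, we may assume that $g\in N$ and $g_{12}\notin I_1$.

For each $k$, the words in $s_0,s_1$ of length $k$ and the corresponding words in $t_0,t_1$ give an isomorphism $R\cong M_{2^k}(R)$, which respects $I_1$. It identifies $G$ with $\GL_n(R)$, where $n=10\cdot2^k$. The block replacing $g_{12}$ has an entry outside $I_1$. By (\ref{far}), for large $k$ the block replacing $(g^{-1})_{34}$ has a zero entry. So, working in $\GL_n(R)$ and renumbering again, we may assume that
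$$g_{12}\notin I_1,\qquad (g^{-1})_{34}=0.$$

Let $\rho=e_3^tg^{-1}$ and $y,y'\in R$. The element
$$h=[g,e_{23}(y)]=(1+ge_2y\rho)(1+e_2ye_3^t)\in N$$
satisfies $he_4=e_4$ and $e_1^th^{-1}=e_1^t+g_{12}y\rho$. Hence $N$ contains
$$[h,e_{41}(y')]=1+e_4v,\qquad\mbox{where }v=y'g_{12}y\rho\mbox{ and }v_4=0.$$
By Theorem \ref{ring}(iii), we can choose $y,y'$ with $y'g_{12}y\notin I_1$. This element equals $vge_3$, so some entry $v_j$ lies outside $I_1$.

For $l\notin\{4,j\}$ and $i\notin\{4,l\}$, commutators with $e_{jl}(x)$ and then with $e_{i4}(x')$ show that $e_{il}(x'v_jx)\in N$ for all $x,x'\in R$. Since $Rv_jR=R$, we get $e_{il}(R)\subseteq N$. Since $R^2=R$, further commutators give $\E_n(R)\subseteq N$. By Theorem \ref{fp}, $N=G$. \qed

We can now prove the Main Theorem. The group $G$ is finitely presented by Theorem \ref{fp}, and $G_k=\varphi^k(G)\cong G$. Let $N\neq1$ be normal in $G$, and let $k$ be greatest with $N\subseteq G_k$. Then $\varphi^{-k}(N)$ is a normal subgroup of $G$ not contained in $G_1$. Theorem \ref{normal} gives $N=G_k$. Taking $\Gamma=H$ in Proposition \ref{A}, we have proved the existence statement.

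Now let $\Gamma_0$ be finitely generated with solvable word problem. By \cite[Section 1]{OA}, it embeds in a finitely presented group $\Gamma$ which has a faithful $2$--transitive action on a countably infinite set with finitely generated point stabilizers. This action is admissible, so we may use $\Gamma$ in Proposition \ref{A}. Then $\Gamma\leq\Lambda^\times$, and $g\mapsto1+\kappa(g-1)$ embeds $\Lambda^\times$ in $\GL_1(R)\leq G$.

Conversely, let $G$ be any group as in the Main Theorem, and fix an isomorphism $\varphi:G\to G_1$ and an element $g\neq1$. Each $G_k\cong G$ has a unique maximal normal subgroup. This subgroup is characteristic in $G_k$, hence normal in $G$, and so it is $G_{k+1}$. Therefore $\varphi^k(G)=G_k$. It follows that a word is non--trivial in $G$ if and only if its normal closure contains $\varphi^k(g)$ for some $k$. As $G$ is finitely presented, both the trivial and the non--trivial words can be enumerated. So $G$ and its finitely generated subgroups have solvable word problem, and the proof is complete.

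\end{document}
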